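\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\grad}{\operatorname{grad}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}{Hypothesis}[section]

\begin{document}

\title{Lin's method and Thom's stability problem\\ for families of gradients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Thom asked whether generic $k$-parameter families of gradient vector fields are structurally stable. The answer is known to be positive for $k\le2$ and negative for $k\ge8$. We show that it is negative for every $k\ge3$, on every closed manifold of dimension at least two. In dimension at least four this is so even among families all of whose equilibria are hyperbolic. The proof rests on jump estimates for Lin orbits near a heteroclinic orbit of codimension three. These estimates force equivalences between unfoldings to act affinely on a certain first integral, which yields arbitrarily many moduli.
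\end{abstract}

\section{Introduction}\label{sec:intro}

Gradient systems depending on parameters are the basic models of catastrophe theory \cite{Thom}. Singularity theory describes their equilibria, but their phase portraits also depend on the orbits that connect the equilibria \cite{Gu}. A single generic gradient vector field is structurally stable \cite{Sm,PS}. Thom asked whether this remains true for generic $k$-parameter families, above all in the range $k\le4$ of the elementary catastrophes; see \cite{PT,CP}.

Palis and Takens \cite{PT} gave a positive answer for $k=1$. For $k=2$ the answer is also positive, by work of Vegter \cite{Ve} on three-manifolds and of Dias Carneiro and Palis \cite{CP} in every dimension. In the other direction, Takens \cite{Ta85} found moduli in families with $k\ge8$ parameters. We know of no earlier answer for $3\le k\le7$.

Lin's method \cite{Lin,Sa} replaces the search for orbits near a heteroclinic chain by the study of the jumps of piecewise orbits with prescribed boundary data. Knobloch and Rie\ss\ \cite{KR} extended it to chains through periodic orbits. They treat the long passage near the periodic orbit by a separate map and couple it to transitions of fixed length. Each jump is then the sum of a splitting function and an exponentially small term whose leading coefficient is known. We obtain jumps of a similar form for long passages near equilibria, or near equilibria that have just disappeared. Our use of them is different: we ask which boundary data give zero jump \emph{at one and the same parameter value}.

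Let $M$ be a closed manifold of dimension $n$ and let $D$ be the closed unit ball of $\R^k$. A \emph{gradient family} is a family of ODE
\begin{equation}\label{eq:system}
\dot x=X_\mu(x)=\grad_{g_\mu}V_\mu(x),\qquad x\in M,\quad\mu\in D,
\end{equation}
where the metric $g_\mu$ and the potential $V_\mu$ are $C^\infty$ in $(x,\mu)$. The space $\mathcal G^k(M)$ of these families carries the $C^\infty$ topology. As in \cite{PT,CP}, an \emph{equivalence} from $X$ to $\tilde X$ is a homeomorphism
\[
H(x,\mu)=(h_\mu(x),\varphi(\mu))
\]
of $M\times D$ such that $h_\mu$ maps the oriented orbits of $X_\mu$ onto those of $\tilde X_{\varphi(\mu)}$. A family is \emph{stable} if it is equivalent to all nearby families.

We prove that for all $n\ge2$ and $k\ge3$ the space $\mathcal G^k(M)$ contains a nonempty open set without any stable family. Together with \cite{PT,CP} this settles Thom's problem: for $n\ge2$, stable families are dense if and only if $k\le2$. The result also holds if the metric is prescribed and only the potential varies. For $n\ge4$ it holds among families whose potentials are all Morse functions, so that no catastrophe occurs at all.

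The mechanism is a heteroclinic orbit of codimension three from an equilibrium $e_-$ to an equilibrium $e_+$. Orbits that arrive near $e_-$ carry a first integral $c$, and orbits that leave $e_+$ carry a first integral $\theta$. The jump of a Lin orbit with these data is, to leading order,
\[
m+\rho Ac-B\theta .
\]
Here $\rho\ne0$ is a constant, $m$ is a splitting function, and $A,B>0$ are small factors that come from the two passages. Three parameters suffice to let $m$, $A$ and $B$ tend to zero with arbitrary ratios. The limiting relations between $c$ and $\theta$ therefore include all straight lines with slope of a given sign. An equivalence has to respect these relations, and so it is affine in $c$. If three separatrices arrive at $e_-$ with values $c_1,c_2,c_3$, then $(c_3-c_1)/(c_2-c_1)$ is a modulus.

Related ideas are known for systems with recurrence. Continuity of an equivalence in the parameter leads to rigidity for families of diffeomorphisms \cite{NPT,Ro}. One of our two connections is half of the planar ensemble called `lips', whose asymptotically affine transition maps were exploited by Kotova and Stanzo \cite{KS}. Affine limit maps also govern heterodimensional cycles \cite{LT}. Ilyashenko, Kudryashov and Schurov \cite{IKS} found robustly unstable three-parameter families on the sphere. The phenomena in these works involve periodic orbits or polycycles, which gradients do not have.

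Section~\ref{sec:lin} sets up Lin's method near the connection. Its main result is theorem~\ref{thm:lines}, which identifies the limiting relations and is derived from the jump estimate in lemma~\ref{lem:jump}. In section~\ref{sec:rigid} we deduce the rigidity of equivalences, theorem~\ref{thm:rigid}, and its consequence for incoming separatrices, corollary~\ref{cor:marked}. Section~\ref{sec:thom} contains the application to Thom's problem, theorem~\ref{thm:main} and corollary~\ref{cor:thom}.

\section{Lin's method for connections of codimension three}\label{sec:lin}

Let $X$ be a gradient family and $\mu_*$ an interior point of $D$. Let $\Gamma$ be an orbit of $X_{\mu_*}$ from an equilibrium $e_-$ to an equilibrium $e_+$. All eigenvalues at equilibria are real. We admit two types of connection.
\begin{description}
\item[(S)] Here $n\ge2$. Both equilibria are quadratic saddle-nodes: zero is a simple eigenvalue, and the quadratic term on the centre manifold does not vanish. At $e_-$ all other eigenvalues are negative. At $e_+$ exactly one eigenvalue is positive. The orbit $\Gamma$ tends to $e_+$ along the centre direction.
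\item[(H)] Here $n\ge4$. Both equilibria are hyperbolic, with $\dim W^u(e_-)=1$ and $\dim W^u(e_+)=3$.
\end{description}

For type (H) let $d(\mu)\in\R^3$ measure, in a cross-section of $\Gamma$, the position of the unstable separatrix of $e_-$ relative to $W^s(e_+)$. Put $\Lambda=d$. For type (S) let $\nu_\pm(\mu)$ be the extreme value of the vector field on a local centre manifold of $e_\pm$. Let $d(\mu)\in\R$ measure the position of the centre manifold of $e_-$ relative to a centre-stable manifold of $e_+$, and put $\Lambda=(\nu_-,\nu_+,d)$. In both cases the connection persists, near $\mu_*$, exactly on $K:=\Lambda^{-1}(0)$.

\begin{hyp}\label{hyp:rank}
The differential of $\Lambda$ at $\mu_*$ has rank three.
\end{hyp}

So $K$ is a manifold of dimension $k-3$. The hypothesis does not depend on the choices made. Indeed, for type (S) the differentials of $\nu_\pm$ are determined up to nonzero factors, and on $\{\nu_-=\nu_+=0\}$ the function $d$ measures the distance between $W^u(e_-)$ and $W^s(e_+)$.

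The local invariant manifolds, constructed with a fixed cut-off, depend continuously on the family in each $C^r$ topology \cite{HPS}. Hence $\Lambda$ depends continuously on the family in the $C^1$ topology. It follows that every family near $X$ has a connection of the same type, satisfying hypothesis~\ref{hyp:rank}, at a parameter value near $\mu_*$.

\begin{hyp}\label{hyp:nf}
For $\mu$ near $\mu_*$ there are $\mu$-dependent coordinates near $e_\pm$, of class $C^2$ in all variables, in which \eqref{eq:system} has the following form. For type {\rm(S)},
\begin{equation}\label{eq:nfS}
\begin{aligned}
e_-:\quad&\dot z=f_-(z,\mu),\quad \dot x_j=-\lambda_j(z,\mu)x_j,\\
e_+:\quad&\dot z=f_+(z,\mu),\quad \dot y=\gamma(z,\mu)y,\quad \dot w_j=-\kappa_j(z,\mu)w_j,
\end{aligned}
\end{equation}
where $x\in\R^{n-1}$, $y\in\R$, $w\in\R^{n-2}$, and $f_\pm=\nu_\pm(\mu)+z^2\hat f_\pm(z,\mu)$ with $\hat f_\pm$ continuous and positive. For type {\rm(H)},
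\begin{equation}\label{eq:nfH}
\begin{aligned}
e_-:\quad&\dot u=\lambda_0(\mu)u,\quad \dot x_j=-\lambda_j(\mu)x_j,\\
e_+:\quad&\dot y_j=\gamma_j(\mu)y_j,\quad \dot w_j=-\kappa_j(\mu)w_j,
\end{aligned}
\end{equation}
where $x\in\R^{n-1}$, $y\in\R^3$, $w\in\R^{n-3}$. The right-hand sides are $C^2$. All rates are positive, $\lambda_1<\dots<\lambda_{n-1}$ and $\gamma_1<\gamma_2<\gamma_3$.
\end{hyp}

This holds under a nonresonance condition, see lemma~\ref{lem:nf}. Let $O_\pm$ be the box around $e_\pm$ in which all coordinates have modulus less than $2\delta$. We take $\delta$ and $|\mu-\mu_*|$ so small that the rates and the gaps between the ordered rates are bounded away from zero on the boxes.

For type (S) we use the cross-sections $\Sigma_-=\{z=\delta\}\subset O_-$ and $\Sigma_+=\{z=-\delta\}\subset O_+$. For small $\delta$ the orbit $\Gamma$ crosses $\Sigma_+$ inside the box, because along $\Gamma$ the coordinate $w$ decays exponentially and $z$ only algebraically. For type (H) we choose the sign of $u$ such that $\Gamma$ leaves $e_-$ with $u>0$. We put $\Sigma_-=\{u=\delta\}$ and let $\Sigma_+\subset O_+$ be a section $w_j=\mathrm{const}\neq0$ through a point of the local part of $\Gamma$.

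We write $v$ for the coordinate $x$ on $\Sigma_-$, and $G(v,\mu)$ for the $y$-component of the transition map $\Sigma_-\to\Sigma_+$ along $\Gamma$. We may take $d(\mu)=G(0,\mu)$. The last hypothesis excludes inclination flips.

\begin{hyp}\label{hyp:flip}
Let $J=D_vG(0,\mu_*)$. For type {\rm(S)}, $\rho:=J_{11}\ne0$. For type {\rm(H)}, $J_{31}\ne0$ and $\rho:=J_{22}-J_{21}J_{32}/J_{31}\ne0$.
\end{hyp}

If the three hypotheses hold at $\mu_*$, they hold with the same coordinates at all nearby points of $K$.

Next we define the boundary data. For type (S), the \emph{entry points} are the points of $O_-$ with $z<0$, and the \emph{exit points} are the points of $O_+$ with $w=0$, $z>0$. We put
\[
c=x_1\exp\int_{-\delta}^z\frac{\lambda_1}{f_-}\,d\zeta,\qquad
\theta=y\exp\Big(-\int_{\delta}^z\frac{\gamma}{f_+}\,d\zeta\Big).
\]
For type (H), the entry points are the points of $O_-$ with $u=0$, $x_1>0$, and the exit points are the points of $O_+$ with $w=0$, $y_1>0$. We put
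\[
c=\frac{x_2}{x_1^{\alpha}},\qquad\theta=\frac{y_2}{y_1^{\beta}},\qquad
\alpha=\frac{\lambda_2}{\lambda_1}>1,\qquad\beta=\frac{\gamma_2}{\gamma_1}>1 .
\]
Near an entry point, $c$ is a $C^1$ function of the point and of $\mu$, and it is constant along orbits. The same holds for $\theta$ near an exit point. The values $c(\xi)$ and $\theta(\eta)$ at entry and exit points are taken at $\mu=\mu_*$. Note that $c$ is a submersion on the manifold of entry points, and $\theta$ on the manifold of exit points.

An entry point $\xi$ and an exit point $\eta$ determine a chain $\mathcal C(\xi,\eta)$ of $X_{\mu_*}$. It consists of the forward orbit of $\xi$, the set $\{e_-\}\cup\Gamma\cup\{e_+\}$, and the backward orbit of $\eta$.

\begin{defn}\label{def:linked}
Finitely many pairs $(\xi_i,\eta_i)$ of entry and exit points are \emph{linked} if there is one sequence $\mu_l\to\mu_*$ with the following property. For each $i$ there are orbit segments of $X_{\mu_l}$ whose initial points tend to $\xi_i$, whose end points tend to $\eta_i$, and which converge to $\mathcal C(\xi_i,\eta_i)$ in the Hausdorff distance.
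\end{defn}

\begin{thm}\label{thm:lines}
Assume hypotheses~\ref{hyp:rank}--\ref{hyp:flip}.
\begin{enumerate}
\item[(i)] If the pairs $(\xi_i,\eta_i)$ are linked, then the points $(c(\xi_i),\theta(\eta_i))\in\R^2$ lie on a straight line.
\item[(ii)] If there are $\theta_0\in\R$ and $\varepsilon>0$ with $\theta(\eta_i)=\theta_0+\rho\varepsilon c(\xi_i)$ for all $i$, then the pairs $(\xi_i,\eta_i)$ are linked.
\end{enumerate}
\end{thm}

The proof is given in section~\ref{sec:lines}. We first justify hypothesis~\ref{hyp:nf} and estimate the jump.

\subsection{The flow near the equilibria}

We use Takens' partial linearization theorem \cite{Ta71} in its version for families \cite{IY,IL}. Consider an equilibrium of a $C^\infty$ family at $\mu=\mu_*$, and let $a_j$ be its eigenvalues off the imaginary axis. Suppose that $\sum n_ja_j$ differs from $0$ and from every $a_i$ whenever the $n_j$ are nonnegative integers with $\sum n_j\ge2$. Then for every finite $r$ there are local coordinates $(z,\omega)$, of class $C^r$ in the point and in $\mu$, in which the family reads
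\begin{equation}\label{eq:takens}
\dot z=f(z,\mu),\qquad\dot\omega=L(z,\mu)\,\omega .
\end{equation}
Here $z$ is the centre variable and $L(0,\mu_*)$ has the eigenvalues $a_j$.

\begin{lem}\label{lem:nf}
Hypothesis~\ref{hyp:nf} holds if at each of $e_-$ and $e_+$ the nonzero eigenvalues are linearly independent over $\mathbb Q$.
\end{lem}

\begin{proof}
The nonresonance condition holds, so we have \eqref{eq:takens} with $r$ as large as we wish. The eigenvalues of $L(0,\mu_*)$ are real and distinct. For type (H) there is no variable $z$, and we diagonalize $L(\mu)$.

For type (S) consider the flow that \eqref{eq:takens} induces on $(z,\mu,[\omega])$, where $[\omega]$ lies in projective space. Each eigenline of $L(0,\mu_*)$ is an equilibrium of this flow and is hyperbolic in the projective directions. A centre manifold of it is a graph over $(z,\mu)$, that is, an invariant field of lines. With these lines as axes, $L$ is diagonal. Finally we shift $z$ so that the critical point of $f(\cdot,\mu)$ is at zero, and we choose the sign of $z$ so that $f_{zz}>0$.
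\end{proof}

\subsection{The jump function}

A \emph{Lin orbit} is a pair $(o^-,o^+)$ of orbit segments of $X_\mu$ of the following kind. The segment $o^-$ runs in $O_-$ up to a point $v\in\Sigma_-$ and then follows $\Gamma$ to $\Sigma_+$. The segment $o^+$ starts in $\Sigma_+$ and stays in $O_+$. We write $y$ for the $y$-coordinate of its initial point. The end point of $o^-$ and the initial point of $o^+$ may differ only in the coordinate $y$ for type (S), and only in $y_2$ for type (H). The jump is
\[
\Xi=G(v,\mu)-y\quad\text{for type (S)},\qquad
\Xi=G_2(v,\mu)-y_2\quad\text{for type (H)}.
\]
A sequence of Lin orbits \emph{has the limit} $(\xi,\eta)$ if $\mu\to\mu_*$, $v\to0$, $y\to0$, the initial points of $o^-$ tend to the entry point $\xi$, and the end points of $o^+$ tend to the exit point $\eta$.

For type (S) the segments of such a sequence pass from $z<0$ to $z>0$ in both boxes, so that $\nu_\pm(\mu)>0$. We define
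\[
A=\exp\Big(-\int_{-\delta}^\delta\frac{\lambda_1}{f_-}\,d\zeta\Big),\qquad
B=\exp\Big(-\int_{-\delta}^\delta\frac{\gamma}{f_+}\,d\zeta\Big).
\]
These are continuous functions of $\mu$ alone. The passage times $\int_{-\delta}^\delta d\zeta/f_\pm$ tend to infinity as $\nu_\pm\to0^+$, uniformly in the other parameters. Hence $A\to0$ as $\nu_-\to0^+$ and $B\to0$ as $\nu_+\to0^+$, also uniformly.

For type (H) we have $v_1,y_1>0$, and we define
\[
A=v_1^{\alpha},\qquad B=y_1^{\beta}.
\]

\begin{lem}\label{lem:jump}
There is a $C^1$ function $m(\mu)$ such that along every sequence of Lin orbits with limit $(\xi,\eta)$
\begin{equation}\label{eq:jump}
\Xi=m(\mu)+\rho A\,c(\xi)-B\,\theta(\eta)+o(A+B).
\end{equation}
For type {\rm(S)}, $m=d$. For type {\rm(H)} there are also $C^1$ functions $m_1,m_2$ with
\begin{equation}\label{eq:m12}
v_1=m_1(\mu)+O(A+B),\qquad y_1=m_2(\mu)+O(A+B),
\end{equation}
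and the map $(m_1,m_2,m)$ vanishes at $\mu_*$ and has rank three there.
\end{lem}

\begin{proof}
For type (S) we integrate \eqref{eq:nfS} with $z$ as the independent variable. This gives
\[
v_1=A\,(c(\xi)+o(1)),\qquad y=B\,(\theta(\eta)+o(1)).
\]
For $j\ge2$ we get $v_j=o(A)$, because $\lambda_j-\lambda_1$ is bounded away from zero and the passage time tends to infinity. By the mean value theorem, $G(v,\mu)=d(\mu)+\rho A\,c(\xi)+o(A)$, and \eqref{eq:jump} follows.

For type (H) a Lin orbit satisfies $G_1(v,\mu)=y_1$ and $G_3(v,\mu)=y_3$. Write $v'=(v_2,\dots,v_{n-1})$. As $J_{31}\ne0$, the equation $G_3=y_3$ can be solved for $v_1$. Inserting the solution into $G_1$ and $G_2$ we obtain $C^1$ functions $R_1,R_2,R$ with
\begin{equation}\label{eq:cross}
v_1=R_1(v',y_3,\mu),\qquad y_1=R_2(v',y_3,\mu),\qquad G_2(v,\mu)=R(v',y_3,\mu).
\end{equation}
At $(0,0,\mu_*)$ we have $\partial R/\partial v_2=\rho$. Let $m_1,m_2,m$ be the values of $R_1,R_2,R$ at $(0,0,\mu)$. To first order in $\mu-\mu_*$,
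\[
m_1=-d_3/J_{31},\qquad m_2=d_1+J_{11}m_1,\qquad m=d_2+J_{21}m_1 .
\]
This is an invertible linear function of $d$, so the rank is three by hypothesis~\ref{hyp:rank}.

Let $x$ belong to the initial point of $o^-$ and $\bar y$ to the end point of $o^+$. By \eqref{eq:nfH},
\begin{equation}\label{eq:powers}
v_j=x_j\,(v_1/x_1)^{\lambda_j/\lambda_1},\qquad y_j=\bar y_j\,(y_1/\bar y_1)^{\gamma_j/\gamma_1}.
\end{equation}
Therefore $v_2=A\,(c(\xi)+o(1))$ and $v_j=o(A)$ for $j\ge3$. Likewise $y_2=B\,(\theta(\eta)+o(1))$ and $y_3=o(B)$. Now \eqref{eq:jump} and \eqref{eq:m12} follow from \eqref{eq:cross} and the mean value theorem.
\end{proof}

\subsection{Closing several jumps at once --- the proof of theorem~\ref{thm:lines}}\label{sec:lines}

\begin{proof}[Proof of (i)]
Fix $i$ and consider the segments from definition~\ref{def:linked}. They come arbitrarily close to $\Gamma\cap\Sigma_-$. So for large $l$ they cross $\Sigma_-$ at points $v\to0$ and then follow $\Gamma$ to $\Sigma_+$, where $y\to0$.

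The potential increases along the segments, and it increases strictly along the chain. Hence the parts of the segments before $\Sigma_-$ accumulate only on the part of the chain before $\Sigma_-$, which is a compact subset of $O_-$. In the same way the parts after $\Sigma_+$ lie in $O_+$. Thus the segments are Lin orbits with $\Xi=0$ and with limit $(\xi_i,\eta_i)$.

Let $A_i,B_i$ be the corresponding factors and put $E=\max_i(A_i+B_i)$. We claim that
\begin{equation}\label{eq:same}
A_i=A_1+o(E),\qquad B_i=B_1+o(E).
\end{equation}
For type (S) the factors do not depend on $i$. For type (H), \eqref{eq:m12} shows that the values of $v_1$ for different $i$ differ by $O(E)$. They tend to zero, and $\alpha$ is bounded away from $1$, so their $\alpha$-th powers differ by $o(E)$. The same argument applies to $y_1$ and $\beta$. This proves \eqref{eq:same}.

Along a subsequence, $A_1/E\to a$ and $B_1/E\to b$, and $a+b=1$ by \eqref{eq:same}. We divide \eqref{eq:jump} by $E$ and find
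\[
b\,\theta(\eta_i)-\rho a\,c(\xi_i)=\lim_{l\to\infty} m(\mu_l)/E .
\]
The right-hand side does not depend on $i$, and $(\rho a,b)\ne(0,0)$.
\end{proof}

\begin{proof}[Proof of (ii)]
We construct a sequence $\mu_l$ that depends only on $\theta_0$ and $\varepsilon$. We then show that it serves every pair $(\xi,\eta)$ with $\theta(\eta)=\theta_0+\rho\varepsilon c(\xi)$.

\emph{Type (S).} Restrict $\mu$ to a three-dimensional slice through $\mu_*$ on which $(\nu_-,\nu_+,d)$ are coordinates. Extend $A$ continuously by $0$ to $\nu_-=0$. For large $l$ fix $\nu_+\in(0,1/l)$ so small that on the rectangle $0\le\nu_-\le1/l$, $|d|\le1/l$ we have
\[
|\theta_0|B<1/l,\qquad \varepsilon B<\min\{A:\ \nu_-=1/l\}.
\]
Then $A-\varepsilon B$ has opposite signs on the sides $\nu_-=0$ and $\nu_-=1/l$. Also $d-\theta_0B$ has opposite signs on the sides $d=\pm1/l$. By the Poincar\'e--Miranda theorem there is a point $\mu_l$ with
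\[
A=\varepsilon B,\qquad d=\theta_0B .
\]
At this point $\nu_->0$, and $\mu_l\to\mu_*$.

Follow the orbit of $X_{\mu_l}$ through $\xi$. It stays in $O_-$ until it meets $\Sigma_-$, and it reaches $\Sigma_+$ with
\[
y=d+\rho A\,c(\xi)+o(A)=B\,(\theta(\eta)+o(1)).
\]
Continue it by \eqref{eq:nfS} until $z$ takes its value at $\eta$. Then $\theta\to\theta(\eta)$ and $w\to0$, so the end point tends to $\eta$. Each coordinate is monotone along the segment, so the segment does stay in $O_+$.

For every $r>0$ the parts of the segments outside the two regions $|z|<r$ converge to the corresponding parts of the chain, by continuous dependence. By monotonicity of the coordinates, the remaining parts lie in neighbourhoods of $e_\pm$ that shrink with $r$. Hence the segments converge to $\mathcal C(\xi,\eta)$.

\emph{Type (H).} Restrict $\mu$ to a slice on which $(m_1,m_2,m)$ are coordinates. Let $\alpha_*,\beta_*$ be the exponents at $\mu_*$ and define $\mu_l$ by
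\[
m_1=(\varepsilon l^{-\beta_*})^{1/\alpha_*},\qquad m_2=l^{-1},\qquad m=\theta_0l^{-\beta_*}.
\]
Then $|\mu_l-\mu_*|$ is bounded by a negative power of $l$, so $|\mu_l-\mu_*|\log l\to0$. With the exponents taken at $\mu_l$ we therefore have
\[
m_1^{\alpha}=(\varepsilon+o(1))\,l^{-\beta_*},\qquad m_2^{\beta}=(1+o(1))\,l^{-\beta_*}.
\]

For $(v_1,y_1)$ in the rectangle $[m_1/2,2m_1]\times[m_2/2,2m_2]$ define $v'$ and $y_3$ by \eqref{eq:powers}, with $x=x(\xi)$ and $\bar y=y(\eta)$. Then $v'$ and $y_3$ are $O(l^{-\beta_*})$. Hence
\[
(R_1,R_2)(v',y_3,\mu_l)=(m_1,m_2)+O(l^{-\beta_*}).
\]
Since $\alpha_*,\beta_*>1$, the error is $o(m_1)$ and $o(m_2)$. For large $l$ the map $(v_1,y_1)\mapsto(R_1,R_2)$ thus sends the rectangle into itself. Brouwer's theorem gives a fixed point, and this point satisfies $v_1/m_1\to1$ and $y_1/m_2\to1$.

Consider the orbit of $X_{\mu_l}$ through the point $v\in\Sigma_-$ so obtained. It reaches $\Sigma_+$ with the prescribed values $y_1$ and $y_3$, and with
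\[
y_2=R(v',y_3,\mu_l)=l^{-\beta_*}\big(\theta_0+\rho\varepsilon c(\xi)+o(1)\big).
\]
So $y_2/y_1^\beta\to\theta(\eta)$. Follow this orbit backward until $x=x(\xi)$, and forward until $y_1=y_1(\eta)$. Both times tend to infinity. By the linear equations \eqref{eq:nfH} the ends tend to $\xi$ and $\eta$, and the segments converge to $\mathcal C(\xi,\eta)$.
\end{proof}

\section{Rigidity of equivalences}\label{sec:rigid}

Let $X$ and $\tilde X$ have connections $\Gamma$ and $\tilde\Gamma$ of the same type at $\mu_*$ and $\tilde\mu_*$, both satisfying hypotheses~\ref{hyp:rank}--\ref{hyp:flip}. Objects that belong to $\tilde X$ carry a tilde.

\begin{thm}\label{thm:rigid}
Let $H$ be an equivalence from $X$ to $\tilde X$ with $\varphi(\mu_*)=\tilde\mu_*$. Suppose that $h:=h_{\mu_*}$ maps $\Gamma$ to $\tilde\Gamma$, and that it maps some nonempty open set of exit points to exit points. Let $\xi_1,\xi_2,\xi_3$ be entry points whose images are entry points. Then the numbers $c_i=c(\xi_i)$ and $\tilde c_i=\tilde c(h(\xi_i))$ satisfy
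\begin{equation}\label{eq:affine}
(\tilde c_2-\tilde c_1)(c_3-c_1)=(\tilde c_3-\tilde c_1)(c_2-c_1).
\end{equation}
\end{thm}

To turn \eqref{eq:affine} into an invariant we need incoming orbits that every equivalence recognizes.

\begin{defn}
A \emph{marked orbit} is an orbit of $X_{\mu_*}$ from a hyperbolic equilibrium $p$ to $e_-$ with the following property. For type {\rm(S)}, $\dim W^u(p)=1$ and the orbit tends to $e_-$ along the centre direction. For type {\rm(H)}, $\dim W^u(p)=2$ and $W^u(p)$ meets $W^s(e_-)$ transversally along the orbit.
\end{defn}

In both cases the orbit is an isolated transverse intersection. It has a locally unique continuation to all nearby vector fields for which the connection persists.

Now let $X$ satisfy hypotheses~\ref{hyp:rank}--\ref{hyp:flip} at a parameter value $\mu_0$. Suppose that $X_{\mu_0}$ has marked orbits $\Gamma_1,\dots,\Gamma_N$, each containing entry points. Let $X^t$, $t\in\R^N$, be a smooth deformation of $X=X^0$ through gradient families that coincide with $X$ on $O_\pm$ and near $\Gamma$. The manifold $K$ and the function $c$ are then the same for all $t$. For small $t$ and for $\mu\in K$ near $\mu_0$ let $c_i(t,\mu)$ be the value of $c$ on the continuation of $\Gamma_i$. The map
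\[
C(t,\mu)=(c_1(t,\mu),\dots,c_N(t,\mu))
\]
is of class $C^1$.

\begin{cor}\label{cor:marked}
Suppose that $c_1(0,\mu_0)\ne c_2(0,\mu_0)$. Then there is $\delta_0>0$ with the following property. Let $|t|,|t'|<\delta_0$, and let $H$ be an equivalence from $X^t$ to $X^{t'}$ at uniform distance less than $\delta_0$ from the identity. Then $\mu':=\varphi(\mu_0)$ lies in $K$, and there are $a,b\in\R$ with
\begin{equation}\label{eq:Caffine}
C(t,\mu_0)=a\,C(t',\mu')+b\,(1,\dots,1).
\end{equation}
\end{cor}

\subsection{A functional equation --- the proof of theorem~\ref{thm:rigid}}

The map $h$ takes the chain $\mathcal C(\xi,\eta)$ to the chain $\tilde{\mathcal C}(h(\xi),h(\eta))$. As $H$ is uniformly continuous and maps orbit segments to orbit segments, it takes linked pairs to linked pairs.

In the given open set of exit points choose a coordinate box in which $\theta$ is one of the coordinates. On this box $h$ is a continuous injection between manifolds of equal dimension, and so it is open. Since $\tilde\theta$ is a submersion, $\tilde\theta\circ h$ is not constant on the box. Pick two points at which it takes different values. After moving one of them slightly, $\theta$ also takes different values at the two points.

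Join the points by a straight segment $\eta(s)$, $s\in I$, parametrized so that $\theta(\eta(s))=s$. Then
\[
F(s):=\tilde\theta(h(\eta(s)))
\]
is continuous and not constant on the interval $I$.

Let $s$ range over a compact subset of the interior of $I$, and let $\varepsilon>0$ be small. By theorem~\ref{thm:lines}(ii) the three pairs $(\xi_i,\eta(s+\rho\varepsilon c_i))$ are linked. Their images are linked too. By theorem~\ref{thm:lines}(i), applied to $\tilde X$, the points $(\tilde c_i,F(s+\rho\varepsilon c_i))$ are collinear:
\begin{multline*}
(\tilde c_2-\tilde c_1)\big(F(s+\rho\varepsilon c_3)-F(s+\rho\varepsilon c_1)\big)\\
=(\tilde c_3-\tilde c_1)\big(F(s+\rho\varepsilon c_2)-F(s+\rho\varepsilon c_1)\big).
\end{multline*}
Divide by $\rho\varepsilon$ and let $\varepsilon\to0$ in the sense of distributions in $s$. On the interior of $I$ this gives
\[
\big[(\tilde c_2-\tilde c_1)(c_3-c_1)-(\tilde c_3-\tilde c_1)(c_2-c_1)\big]\,F'=0 .
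\]
The distribution $F'$ is not zero, so the bracket vanishes. \qed

\subsection{Marked orbits --- the proof of corollary~\ref{cor:marked}}

Write $h=h_{\mu_0}$. If $\delta_0$ is small, then $\mu'$ is close to $\mu_0$, and $h$ and $h^{-1}$ are close to the identity.

The point $h(e_\pm)$ is an equilibrium of $X^{t'}_{\mu'}$ in $O_\pm$. It is the only one. Indeed, every equilibrium in $O_\pm$ is close to $e_\pm$, so its preimage under $h$ is an equilibrium of $X^t_{\mu_0}$ in $O_\pm$ and equals $e_\pm$. For type (S) it follows from \eqref{eq:nfS} that $\nu_\pm(\mu')=0$.

The orbit $h(\Gamma)$ follows $\Gamma$. Its initial part stays in $O_-$, so it crosses $\Sigma_-$ at $v=0$. Its part after $\Sigma_+$ stays in $O_+$ for all time, so it crosses $\Sigma_+$ at $y=0$. Thus $d(\mu')=0$. This shows that $\mu'\in K$ and that $h(\Gamma)$ is the continuation of $\Gamma$.

In the same way, $h$ maps the $i$-th marked orbit of $X^t_{\mu_0}$ to an orbit that follows it from a local unstable manifold to the local stable set of $h(e_-)$. By local uniqueness, the image is the $i$-th marked orbit of $X^{t'}_{\mu'}$.

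Choose an entry point $\xi_i$ on the $i$-th marked orbit, depending continuously on $t$, and a fixed relatively compact open set of exit points. The forward orbit of $h(\xi_i)$ stays in $O_-$ and tends to $h(e_-)$. The backward orbits of the images of the exit points stay in $O_+$ and tend to $h(e_+)$. The remaining conditions on entry and exit points are strict inequalities, and they survive for small $\delta_0$.

Hence theorem~\ref{thm:rigid} applies to each triple $\xi_1,\xi_2,\xi_i$. For small $\delta_0$ we have $c_1(t',\mu')\ne c_2(t',\mu')$, and \eqref{eq:affine} gives \eqref{eq:Caffine}. \qed

\section{Application to Thom's problem}\label{sec:thom}

\begin{thm}\label{thm:main}
Let $M$ be a closed manifold of dimension $n\ge2$ with a Riemannian metric $g$, and let $3\le k\le N$. There is an open set $\mathcal U\subset\mathcal G^k(M)$, containing a family with $g_\mu\equiv g$, with the following properties.
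\begin{enumerate}
\item[(i)] Every $X\in\mathcal U$ is approximated arbitrarily well by families $X^0$ that admit a smooth deformation $X^t$, with $t$ in a ball of $\R^N$, such that for every family $Y$ the set
\[
\{t:\ X^t\text{ is equivalent to }Y\}
\]
has Hausdorff dimension at most $k-1$. All $X^t$ have the same metrics as $X$.
\item[(ii)] No family in $\mathcal U$ is stable, not even under perturbations of the potential alone.
\end{enumerate}
If $n\ge4$, then $\mathcal U$ can be chosen so that all equilibria of $X_\mu$ are hyperbolic for all $X\in\mathcal U$ and $\mu\in D$.
\end{thm}

Statement (i) is a precise form of the assertion that there are at least $N-k+1$ moduli, and $N$ may be arbitrarily large. Combining (ii) with the density theorems for $k=1$ \cite{PT} and $k=2$ \cite{CP} we obtain the following.

\begin{cor}\label{cor:thom}
On a closed manifold of dimension at least two, the stable families are dense among the $k$-parameter families of gradients if and only if $k\le2$.
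\end{cor}

We fix one of the types (S) and (H), and let $\mathcal U$ be the set of families with the following properties.
\begin{description}
\item[(C1)] At some interior parameter value $\mu_0$ there is a connection $\Gamma$ of the chosen type that satisfies hypothesis~\ref{hyp:rank}.
\item[(C2)] There are $2N$ distinct marked orbits for this connection.
\item[(C3)] For type (H), all equilibria of all $X_\mu$ are hyperbolic.
\end{description}
By the persistence of the connection and of marked orbits,  $\mathcal U$ is open. It remains to show that $\mathcal U$ contains a family with metric $g$, and to prove (i) and (ii).

\subsection{Perturbations of the potential}

We use Fermi coordinates $(s,\omega)$ along an embedded arc. Here $s$ is arclength, and $\omega\in\R^{n-1}$ is given by the normal exponential map and an orthonormal frame. On the arc $\omega=0$ the metric is Euclidean in these coordinates. Consider a potential of the form
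\begin{equation}\label{eq:fermi}
V(s,\omega)=P(s)+\tfrac12\langle Q(s)\omega,\omega\rangle+O(|\omega|^3).
\end{equation}
Then the arc is invariant, with $\dot s=P'(s)$, and at a zero of $P'$ the linearization is $\operatorname{diag}(P'',Q)$. Conversely, $V$ has the form \eqref{eq:fermi} along each nonconstant orbit segment.

\begin{lem}\label{lem:pert}
Let $\Pi$ be the transition map of $\grad V$ between two cross-sections at the ends of a nonconstant orbit segment $\sigma:[0,T]\to M$. Let $\Pi^t$ be the transition map for the potential $V+t\psi$, where $\psi$ is supported in a given neighbourhood of an interior point of $\sigma$.
\begin{enumerate}
\item[(i)] As $\psi$ varies, $\partial_t\Pi^t(\sigma(0))|_{t=0}$ takes every value in the tangent space of the second section.
\item[(ii)] Let $e\ne0$ be a tangent vector of the first section at $\sigma(0)$, and $\ell\ne0$ a covector of the second section at $\sigma(T)$. There is $\psi$ with $d\psi=0$ along $\sigma$ and $\partial_t\,\ell(D\Pi^te)|_{t=0}\ne0$.
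\end{enumerate}
\end{lem}

\begin{proof}
Extend a covector $\ell\ne0$ so that it annihilates $\dot\sigma(T)$, and transport it backward by the adjoint variational equation. With the metric we identify the result with a vector field $\zeta(\tau)$ along $\sigma$. It is nonzero and normal to $\sigma$. Let $\chi(s)\ge0$ be a bump function with short support around the given point, and cut off the functions below away from $\omega=0$.

For (i) take $\psi=\chi(s)\langle b,\omega\rangle$, where $b$ is the value of $\zeta$ at the given point. Variation of constants gives
\[
\partial_t\,\ell(\Pi^t(\sigma(0)))|_{t=0}=\int_0^T\chi\,\langle\zeta,b\rangle\,d\tau>0 .
\]
So no nonzero covector annihilates the linear space of attainable values.

For (ii) let $e^\perp(\tau)$ be the normal component of the solution of the variational equation that starts at $e$. It does not vanish. Choose a symmetric matrix $Q$ with $\langle Q\zeta,e^\perp\rangle>0$ at the given point, and take $\psi=\frac12\chi(s)\langle Q\omega,\omega\rangle$. Then $\sigma$ remains an orbit, and the derivative in question is $\int_0^T\chi\,\langle Q\zeta,e^\perp\rangle\,d\tau>0$.
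\end{proof}

\subsection{Families with marked connections}

\begin{lem}\label{lem:exist}
The set $\mathcal U$ contains a family with $g_\mu\equiv g$.
\end{lem}

\begin{proof}
\emph{The connection.} Take a short embedded arc, with $s$ ranging over a neighbourhood of $[-s_0,s_0]$. Define $V$ near the arc by \eqref{eq:fermi} without remainder, and extend it smoothly to $M$. Let $Q(-s_0)$ be negative definite and $Q(s_0)$ invertible.

For type (S) take $P'(s)=(s_0^2-s^2)^2$, and let $Q(s_0)$ have exactly one positive eigenvalue. At $s=\pm s_0$ the arc is a centre manifold, so these points are quadratic saddle-nodes. For type (H) take $P'(s)=s_0^2-s^2$, and let $Q(s_0)$ have exactly three positive eigenvalues. In both cases $\Gamma=\{|s|<s_0,\ \omega=0\}$ is a connection of the required type.

\emph{The marked orbits.} Choose $2N$ points on a common level of $V$ whose orbits tend to $e_-$. For type (S) we require that they do so along the centre direction. Small neighbourhoods of these points are disjoint from each other, from $\Gamma$, and from the forward orbits of the other chosen points.

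In each neighbourhood write $V$ in the form \eqref{eq:fermi} along the orbit, with the chosen point at $s=0$. We change $P$ and $Q$ on a short interval and cut off the change away from $\omega=0$. We do this so that $P'(0)=0$, $P''(0)>0$, $P'(s)>0$ for $s>0$, and $Q(0)$ is invertible. We let $Q(0)$ have no positive eigenvalue for type (S) and exactly one for type (H).

The point $s=0$ is now a hyperbolic equilibrium $p_i$, and the half-arc $s>0$ lies on an orbit from $p_i$ to $e_-$. For type (S) this is a marked orbit. For type (H) we make the intersection of $W^u(p_i)$ with the hypersurface $W^s(e_-)$ transverse by lemma~\ref{lem:pert}(ii). We also make $V$ a Morse function in this case, by a small perturbation away from the closures of all these connections.

\emph{The unfolding.} Put $V_\mu=V+\mu_1\psi_1+\mu_2\psi_2+\mu_3\psi_3$ and $\mu_0=0$.

For type (H) we choose the $\psi_j$ by lemma~\ref{lem:pert}(i), supported near a point of $\Gamma$, such that $d$ has rank three. If they are small, no critical point of $V$ is changed or created, and (C3) holds.

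For type (S) let $\psi_1$ and $\psi_2$ be supported near $e_-$ and $e_+$ respectively, and equal to the arclength coordinate $s$ of $\Gamma$ near these points. Let $\psi_3$ be supported near a point of $\Gamma$, with $\partial d/\partial\mu_3\ne0$. The Jacobian matrix of $(\nu_-,\nu_+,d)$ with respect to $(\mu_1,\mu_2,\mu_3)$ is then triangular with nonzero diagonal.
\end{proof}

\subsection{Moduli --- the proof of theorem~\ref{thm:main}}

Let $X\in\mathcal U$. All perturbations below are arbitrarily small and are added to the potential, so the families remain in $\mathcal U$.

\emph{Step 1: the hypotheses.} Near $e_-$ and $e_+$ we add cut-off quadratic forms that are diagonal in the eigendirections of the nonzero eigenvalues of $X_{\mu_0}$. This changes these eigenvalues independently and keeps the equilibria and their types. So we can make the nonzero eigenvalues at each of $e_\pm$ linearly independent over $\mathbb Q$.

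The value $d(\mu_0)$ may have become nonzero, but it is small. By lemma~\ref{lem:pert}(i) and the implicit function theorem, a small perturbation near a point of $\Gamma$ restores $d(\mu_0)=0$. Lemma~\ref{lem:nf} now gives hypothesis~\ref{hyp:nf} at $\mu_0$. We fix the coordinates and small boxes $O_\pm$. All further perturbations are supported outside these boxes.

By lemma~\ref{lem:pert}(ii) we can achieve $J_{11}\neq0$ for type (S) and $J_{31}\ne0$ for type (H), without moving $\Gamma$. For type (H) the first variation of $\rho$ under a variation $\dot J$ of $J$ is $\ell(\dot Je)$, where
\[
e=\partial_{v_2}-\frac{J_{32}}{J_{31}}\,\partial_{v_1},\qquad \ell=dy_2-\frac{J_{21}}{J_{31}}\,dy_3 .
\]
A second application of the lemma gives $\rho\ne0$. Thus hypothesis~\ref{hyp:flip} holds.

\emph{Step 2: the deformation.} Consider a cross-section of a marked orbit inside $O_-$. By lemma~\ref{lem:pert}(i), a perturbation near an earlier point of this orbit moves its intersection with the section in any prescribed direction within the stable set of $e_-$. If the support is small, the perturbation does not affect $\Gamma$ or the other marked orbits.

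For type (S) every marked orbit contains entry points. For type (H) we arrange that $x_1\ne0$ on all $2N$ marked orbits. After reversing the sign of $x_1$ if necessary, $N$ of them contain entry points. In both cases we retain $N$ such orbits $\Gamma_1,\dots,\Gamma_N$, and we arrange that $c$ takes different values on $\Gamma_1$ and $\Gamma_2$. We call the resulting family $X^0$ and its potential $V_\mu$.

Since $c$ is a submersion, there are functions $\psi_i$, supported near points of $\Gamma_i$, such that the potentials
\[
V^t_\mu=V_\mu+\sum_{i=1}^Nt_i\psi_i
\]
give $\partial c_i/\partial t_i\ne0$ at $(0,\mu_0)$. Moreover $\partial c_i/\partial t_j=0$ for $j\ne i$. Hence $t\mapsto C(t,\mu_0)$ is a $C^1$ diffeomorphism from a small ball around $0$ onto its image. We restrict $t$ to such a ball, of radius less than the number $\delta_0$ of corollary~\ref{cor:marked}.

\emph{Step 3: equivalence classes.} Fix a family $Y$ and let $\mathcal T$ be the set of $t$ for which $X^t$ is equivalent to $Y$. For each $t\in\mathcal T$ choose an equivalence $H_t$ from $Y$ to $X^t$.

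The space of continuous self-maps of $M\times D$ is separable in the uniform metric. So $\mathcal T$ is a countable union of sets $\mathcal T_j$ such that $H_t$ and $H_{t'}$ are at distance less than $\delta_0$ for $t,t'\in\mathcal T_j$. For such $t,t'$ the map $H_{t'}\circ H_t^{-1}$ is an equivalence from $X^t$ to $X^{t'}$, at distance less than $\delta_0$ from the identity.

Fix $t'\in\mathcal T_j$. By corollary~\ref{cor:marked}, for every $t\in\mathcal T_j$ the vector $C(t,\mu_0)$ lies in the image of the map
\[
(a,b,\mu')\longmapsto a\,C(t',\mu')+b\,(1,\dots,1),
\]
where $(a,b)\in\R^2$ and $\mu'\in K$ is near $\mu_0$. This is a $C^1$ map on a manifold of dimension $2+(k-3)=k-1$. So its image has Hausdorff dimension at most $k-1$. By step 2 the same bound holds for $\mathcal T_j$, and hence for $\mathcal T$. This proves (i).

Finally, suppose that some $X\in\mathcal U$ is stable under perturbations of the potential. Choose $X^0$ close to $X$. Then $X^t$ is equivalent to $X$ for all small $t\in\R^N$. As $N>k-1$, this contradicts (i), and (ii) follows.

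Type (S) is available for all $n\ge2$. Type (H) is available for $n\ge4$ and gives the last assertion of the theorem. \qed

\section{Conclusions and outlook}

We used Lin's method to compare all orbits that pass along a connection of codimension three at the same parameter value. The leading terms of the jump put an affine structure on the values of the first integral $c$, and equivalences preserve this structure. As a consequence, the theorem of Dias Carneiro and Palis cannot be extended beyond two parameters. Thom's question has a negative answer for $k=3$ and $k=4$, as well as for all larger $k$.

Our argument uses the continuity of the equivalence in the parameter, which is part of the definition in \cite{PT,CP}. It does not decide whether generic families with $3\le k\le7$ are stable in the weaker sense in which $h_\mu$ may depend discontinuously on $\mu$.

The example with hyperbolic equilibria needs $n\ge4$. It would be interesting to know how many parameters are needed for instability of families of Morse potentials on three-manifolds. Another question is for which degenerate critical points a marked connection of type (S) occurs in the local unfolding. That would carry the present moduli over to the local version of Thom's problem.

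\begin{thebibliography}{99}

\bibitem{CP} M.~J. Dias Carneiro and J.~Palis, Bifurcations and global stability of families of gradients, \emph{Publ. Math. IH\'ES} \textbf{70} (1989), 103--168.

\bibitem{Gu} J.~Guckenheimer, Bifurcation and catastrophe, in \emph{Dynamical Systems} (M.~M. Peixoto, ed.), Academic Press, 1973, 95--109.

\bibitem{HPS} M.~W. Hirsch, C.~C. Pugh and M.~Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{IKS} Yu.~Ilyashenko, Yu.~Kudryashov and I.~Schurov, Global bifurcations in the two-sphere: a new perspective, \emph{Invent. Math.} \textbf{213} (2018), 461--506.

\bibitem{IL} Yu.~Ilyashenko and W.~Li, \emph{Nonlocal Bifurcations}, Math. Surveys Monogr. 66, Amer. Math. Soc., 1999.

\bibitem{IY} Yu.~Ilyashenko and S.~Yakovenko, Finitely-smooth normal forms of local families of diffeomorphisms and vector fields, \emph{Russian Math. Surveys} \textbf{46} (1991), no.~1, 1--43.

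\bibitem{KR} J.~Knobloch and T.~Rie\ss, Lin's method for heteroclinic chains involving periodic orbits, \emph{Nonlinearity} \textbf{23} (2010), 23--54.

\bibitem{KS} A.~Kotova and V.~Stanzo, On few-parameter generic families of vector fields on the two-dimensional sphere, in \emph{Concerning the Hilbert 16th Problem}, Amer. Math. Soc. Transl. Ser.~2, vol.~165, 1995, 155--201.

\bibitem{LT} D.~Li and D.~Turaev, Persistence of heterodimensional cycles, \emph{Invent. Math.} \textbf{236} (2024), 1413--1504.

\bibitem{Lin} X.-B. Lin, Using Melnikov's method to solve Silnikov's problems, \emph{Proc. Roy. Soc. Edinburgh Sect.~A} \textbf{116} (1990), 295--325.

\bibitem{NPT} S.~Newhouse, J.~Palis and F.~Takens, Bifurcations and stability of families of diffeomorphisms, \emph{Publ. Math. IH\'ES} \textbf{57} (1983), 5--71.

\bibitem{PS} J.~Palis and S.~Smale, Structural stability theorems, in \emph{Global Analysis}, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970, 223--231.

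\bibitem{PT} J.~Palis and F.~Takens, Stability of parametrized families of gradient vector fields, \emph{Ann. of Math.} \textbf{118} (1983), 383--421.

\bibitem{Ro} R.~Roussarie, Weak and continuous equivalences for families of line diffeomorphisms, in \emph{Dynamical Systems and Bifurcation Theory}, Pitman Res. Notes Math. Ser. 160, Longman, 1987, 377--385.

\bibitem{Sa} B.~Sandstede, \emph{Verzweigungstheorie homokliner Verdopplungen}, PhD thesis, Universit\"at Stuttgart, 1993.

\bibitem{Sm} S.~Smale, On gradient dynamical systems, \emph{Ann. of Math.} \textbf{74} (1961), 199--206.

\bibitem{Ta71} F.~Takens, Partially hyperbolic fixed points, \emph{Topology} \textbf{10} (1971), 133--147.

\bibitem{Ta85} F.~Takens, Moduli of stability for gradients, in \emph{Singularities and Dynamical Systems}, North-Holland Math. Stud. 103, 1985, 69--79.

\bibitem{Thom} R.~Thom, \emph{Stabilit\'e structurelle et morphog\'en\`ese}, Benjamin, 1972.

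\bibitem{Ve} G.~Vegter, Global stability of generic two-parameter families of gradients on three-manifolds, in \emph{Dynamical Systems and Bifurcations}, Lecture Notes in Math. 1125, Springer, 1985.

\end{thebibliography}

\end{document}
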